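# Nonlinear inhibition of the Rayleigh–Taylor instability by horizontal magnetic fields in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a viscous, incompressible, non-resistive magnetofluid under gravity, in a periodic slab with no-slip walls. For stratified equilibria with a sheared or Diophantine horizontal field, we prove that the classical energy principle implies global nonlinear asymptotic stability. The density and the field may have jumps. In two dimensions this proves inhibition of the Rayleigh–Taylor instability with no-slip walls, at the sharp threshold. In three dimensions a uniform horizontal field cannot inhibit the instability. We show that a sheared one does, although its resonant surfaces are dense.

## 1. Introduction

Let $\Omega=\mathbb T\times(0,1)$, where $\mathbb T$ is a rectangular two-torus, with coordinates $(y_h,z)$. Let $\Lambda$ be the set of nonzero frequencies of $\mathbb T$. In the *two-dimensional case*, all functions are independent of $y_2$ and $\Lambda$ contains only the frequencies $(k_1,0)$. We study

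$$
\begin{gathered}
\varrho(\mathbf v_t+\mathbf v\cdot\nabla \mathbf v)-\mu\Delta \mathbf v+\nabla P=\mathbf b\cdot\nabla \mathbf b-g\varrho e_3,\qquad \varrho_t+\mathbf v\cdot\nabla\varrho=0,\\
\mathbf b_t+\mathbf v\cdot\nabla \mathbf b=\mathbf b\cdot\nabla \mathbf v,\qquad \operatorname{div}\mathbf v=\operatorname{div}\mathbf b=0,\qquad \mathbf v|_{\partial\Omega}=0,
\end{gathered}\tag{1.1}
$$

with constants $\mu>0$ and $g\ge0$. Every state $(\varrho,\mathbf v,\mathbf b)=(\rho(z),0,B(z))$ with $B$ horizontal is an equilibrium. We assume that $\rho\in BV(0,1)$, that $\inf\rho>0$, and that $B$ is piecewise Lipschitz with finitely many pieces.

### Previous results

Whether a horizontal field can hold heavy fluid above light fluid is a question going back to Kruskal and Schwarzschild [10]. The linear answer is given by the energy principle [1], and Suydam's criterion [13] describes the stabilizing effect of shear. Wang [15] found the linear threshold for two viscous fluids in two dimensions. The closest nonlinear results are the following.

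* Jiang–Jiang [8] and Wang [16] proved inhibition by fields *transversal* to the walls. A uniform horizontal field does not inhibit the instability in three dimensions [16].
* Jiang, Jiang and Zhao [9] proved inhibition by a uniform horizontal field in two dimensions, for smooth densities and *Navier slip* walls. They left the no-slip case open.
* Without gravity, Ren, Xiang and Zhang [12] treated a uniform field in a two-dimensional strip. Chen, Zhang and Zhou [3] treated uniform Diophantine fields on the three-torus.
* Cai, Han and Zhao [2] proved stability of nonvanishing fields $b(z)e_1$ in two dimensions, without walls or gravity.
* For small nonconstant equilibria in three dimensions, Ciampa and Lucà [4] constructed special families of relaxing solutions. They describe stability as widely open.

To my knowledge, no nonlinear stability theorem for (1.1) was known for a sheared field in three dimensions, even when $g=0$.

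### Formulation

Let $X=y+\eta(t,y)$ be a volume-preserving flow map of $\mathbf v$, and put $\partial_B=B(z)\cdot\nabla$. As in [1, 9], we perturb the equilibrium by displacing the fluid with the field frozen in:
$$\varrho\circ X=\rho(z),\qquad \mathbf b\circ X=\partial_BX .$$
These relations are preserved by (1.1). They allow every perturbation of the velocity. With $A=\operatorname{Cof}\nabla X$ and $G=A^TA$, the standard Lagrangian reduction [11, 15] gives

$$
\begin{gathered}
\rho u_t-\mu\operatorname{div}(G\nabla u)+A\pi=\partial_B^2\eta,\qquad \pi=\nabla q+g\rho\nabla\eta_3,\\
\eta_t=u,\qquad \det\nabla X=1,\qquad \eta|_{\partial\Omega}=0 .
\end{gathered}\tag{1.2}
$$

Here $q$ is $P\circ X$ minus the hydrostatic pressure. Where the profiles jump, (1.2) describes a free interface without surface tension. Data $(\eta^0,u^0)$ are *admissible* if they vanish on $\partial\Omega$ and satisfy $\det\nabla X=1$ and $A:\nabla u=0$.

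Throughout, $\partial^\alpha$ is a **horizontal** derivative, the indices $a,b$ run over $1,2$, and $\tau=1+t$. We write $\|f\|_{n,p}$ for the norm of $L^p_z(H^n(\mathbb T))$, and set $\|f\|_n=\|f\|_{n,2}$ and $\|f\|=\|f\|_0$. The symbol $p=\nu$ means $L^2$ with respect to the finite measure $\nu=|g\,d\rho|$ on $(0,1)$. With $d\omega=g\,dy_h\,d\rho(z)$, define

$$
W(\xi,\varphi)=\int\partial_B\xi\cdot\partial_B\varphi-\int\xi_3\varphi_3\,d\omega,\qquad [\xi]^2=\|\partial_B\xi\|^2+\|\xi_3\|_{0,\nu}^2 .
$$

Put $W(\xi)=W(\xi,\xi)$ and $[\xi]_n^2=\sum_{|\alpha|\le n}[\partial^\alpha\xi]^2$. The strict energy principle is the condition

**(E)** $W(\xi)\ge c[\xi]^2$ for some $c>0$ and all divergence-free $\xi\in H^1_0(\Omega)$.

We also assume one of two nondegeneracy conditions.

**(S)** *Shear:* $|\{z:|k\cdot B(z)|<\lambda\}|\le C\lambda$ for all $k\in\Lambda$ and $\lambda>0$. In this case put $\sigma=3/8$ and $\ell=0$.

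**(D)** *Diophantine:* $|k\cdot B(z)|\ge c|k|^{-\ell}$ for all $k\in\Lambda$, almost every $z$, and some integer $\ell\ge0$. In this case put $\sigma=1/2$.

### Results

**Theorem 1.** *Assume (E), and either (S) or (D). Let $M=5+40(\ell+4)$. If the data are admissible and*
$$\varepsilon:=\|\nabla^2\eta^0\|_{M-1,\infty}+\|\nabla u^0\|_{M-1}$$
*is sufficiently small, then (1.2) has a unique global solution with $\|(u_t,\nabla^2u,\pi)\|_{M-1}\in L^2_{\rm loc}[0,\infty)$. It satisfies*

$$
\begin{gathered}
\|u\|_4+[\eta]_4\lesssim\varepsilon\tau^{-\sigma-1/2},\qquad \|\nabla_h\nabla\eta\|_4\lesssim\varepsilon\tau^{-\sigma},\\
\|(\nabla_h\eta,\eta_3)\|_{L^\infty}\lesssim\varepsilon\tau^{-1/2},\qquad \int_t^\infty\|\nabla u\|_{L^\infty}\lesssim\varepsilon\tau^{1/4-\sigma}.
\end{gathered}
$$

Thus $X(t)$ converges in $W^{1,\infty}$ to a map $(y_h+\psi_\infty(z),z)$, which leaves the equilibrium unchanged. If $\rho$ and $B$ are Lipschitz, then $\|(\varrho-\rho,\mathbf v,\mathbf b-B)\|_{L^\infty}\lesssim\varepsilon\tau^{-1/2}$.

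The energy principle is sharp in the following sense.

**Proposition 2.** *Suppose $W(\xi)<0$ for some divergence-free $\xi\in H_0^1$. Then the linearized problem has an exponentially growing mode. Moreover, there are arbitrarily small smooth admissible data for which no global solution of (1.2) has $\eta_3\to0$ in $L^1$.*

Below, *stable* means that Theorem 1 applies, and *unstable* means that Proposition 2 applies.

**Corollary 3.**

**(i)** *Let $\rho$ be Lipschitz and $B=\beta B_0$, with $\beta>0$ and $B_0\in C^2[0,1]$. In three dimensions, assume that $B_0\times B_0'$ never vanishes. In two dimensions, assume that all zeros of $B_0\cdot e_1$ are simple. Then*
$$\beta_c^2=\sup\frac{\big(\int\xi_3^2\,d\omega\big)_+}{\|\partial_{B_0}\xi\|^2}<\infty,$$
*where the supremum is over divergence-free $\xi\in H^1_0$ with $\partial_{B_0}\xi\ne0$. The equilibrium is stable for $\beta>\beta_c$ and unstable for $\beta<\beta_c$.*

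**(ii)** *In three dimensions, let $B_0=(\cos\theta z,\sin\theta z,0)$ with $0<\frac34\theta^2\le\min_\Lambda|k|^2$. Let $\rho\in C^1[0,1]$ with $\max\rho'>0$. Then Suydam's criterion gives the exact threshold:*
$$\beta_c=\frac{2\sqrt{g\max\rho'}}{|\theta|}.$$

**(iii)** *Consider two layers of thicknesses $L_\pm$, with constant densities $\rho_+>\rho_-$ and constant fields $B_\pm$, the heavier layer on top. Assume (D). The equilibrium is stable if*
$$\inf_{k\in\Lambda}\ \sum_\pm\frac{(k\cdot B_\pm)^2}{|k|}\coth(|k|L_\pm)>g(\rho_+-\rho_-),$$
*and unstable if the opposite strict inequality holds.*

For $B_0=e_1$ in two dimensions, (i) solves the no-slip problem left open in [9], with the same critical number. Part (iii) gives the nonlinear counterpart of [15] for periodic flows with equal viscosities. In three dimensions, (D) holds for almost every pair $B_\pm$, and the infimum in (iii) is positive whenever $B_+$ and $B_-$ are not parallel.

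We do not treat the threshold cases, unequal viscosities, or perturbations that are not frozen in. The number $M$ of horizontal derivatives is not optimized.

### Method

Under (S), magnetic tension vanishes on the resonant surfaces $k\cdot B(z)=0$. The no-slip condition also prevents us from commuting normal derivatives with the equation. We therefore commute only horizontal derivatives.

Section 4 proves energy estimates that close when the low norms decay at the rate $\tau^{-\sigma}$. Section 5 obtains exactly this rate by integrating the equation in time, which turns a decay estimate into a growth estimate. The coupling of a low and a high norm is in the spirit of the two-tier method of Guo and Tice [7].

## 2. Preliminaries

### 2.1 Inequalities at a fixed frequency

For $k\in\Lambda$, $F=k\cdot B$ and $w\in H^1_0(0,1)$, put $|\!|\!|w|\!|\!|=\|w'\|_{L^2}+\tau^{1/2}\|Fw\|_{L^2}$.

**Lemma 4.** *Uniformly in $k$ and $\tau\ge1$:*

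(a) $\|w\|_{L^\infty}\lesssim\tau^{\sigma-1/2}|\!|\!|w|\!|\!|$;

(b) $\|w\|_{L^2}\lesssim|k|^\ell\tau^{1/2-2\sigma}|\!|\!|w|\!|\!|$;

(c) $\|w\|_{L^1}\lesssim|k|^\ell\tau^{-\sigma}|\!|\!|w|\!|\!|$;

(d) *if $w=(w_h,w_3)$ and $ik\cdot w_h+w_3'=0$, then* $\|w_3\|_{L^2}\lesssim|k|^{\ell+1}\tau^{-\sigma}|\!|\!|w|\!|\!|$;

(e) $\|Fw\|_{L^\infty}^2\lesssim|k|\,\|Fw\|_{L^2}\|w'\|_{L^2}$.

*Proof.* Part (e) is Agmon's inequality on each Lipschitz piece of $B$. Under (D), parts (a)–(d) are immediate.

Under (S), we have $\|w\|_{L^2}^2\le\lambda^{-2}\|Fw\|_{L^2}^2+C\lambda\|w\|_{L^\infty}^2$ and $\|w\|_{L^\infty}^2\le2\|w\|_{L^2}\|w'\|_{L^2}$. Hence
$$\|w\|_{L^2}\lesssim\lambda^{-1}\|Fw\|_{L^2}+\lambda\|w'\|_{L^2}.\tag{2.1}$$
Taking $\lambda=\tau^{-1/4}$ gives (b), and then (a).

A dyadic decomposition gives $\int(\lambda+|F|)^{-2}dz\lesssim\lambda^{-1}$. Thus $\|w\|_{L^1}\lesssim\lambda^{-1/2}(\lambda\|w\|_{L^2}+\|Fw\|_{L^2})$, and the same $\lambda$ gives (c). For (d), apply (2.1) to $w_3$ with $\lambda=\tau^{-1/8}$, and use (b) for $w_h$. ∎

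### 2.2 Geometry and pressure

The columns of $A$ are $\partial_2X\times\partial_3X$, $\partial_3X\times\partial_1X$ and $N=\partial_1X\times\partial_2X$. We have $\partial_jA_{ij}=0$. Differentiating the determinant gives $A:\nabla u=A:\nabla\partial_a\eta=0$. Since $N\cdot\partial_zX=1$, we also have
$$N-e_3=(-\nabla_h\eta_3,\operatorname{div}_h\eta_h)+\partial_1\eta\times\partial_2\eta,\qquad \partial_z\eta_3=-(N-e_3)\cdot\partial_zX.\tag{2.2}$$

Integrate $1=\partial_j(X_3A_{3j})$ over $\mathbb T\times(0,z)$ and use $\int_{\mathbb T}N_3=|\mathbb T|$. This gives $\int_{\mathbb T}\eta_3N_3\,dy_h=0$ for each $z$. When $\nabla\eta$ is small, Poincaré's inequality on $\mathbb T$ therefore yields
$$[\eta]\lesssim\textstyle\sum_a[\partial_a\eta].\tag{2.3}$$

Put $p=q+g\rho\eta_3$. Then $\nabla_hp=\pi_h$, and
$$\int\pi\cdot\varphi=-\int p\operatorname{div}\varphi-\int\eta_3\varphi_3\,d\omega\qquad(\varphi\in H_0^1).\tag{2.4}$$
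With $\Gamma=g\int_{(0,z]}\eta_3\,d\rho$ and $\tilde p=p-\Gamma$, we have $\pi=\nabla\tilde p+(\nabla_h\Gamma,0)$. Since $\partial_z\nabla_h\tilde p=\nabla_h\pi_3$,
$$\|\nabla_h\Gamma\|_{n,\infty}\lesssim[\eta]_{n+1},\qquad\|\pi_h\|_{n,\infty}\lesssim\|\pi\|_{n+1}+[\eta]_{n+1}.\tag{2.5}$$

We use two classical facts about the stationary Stokes problem [14, Ch. I].

* There is a bounded right inverse $\mathcal B$ of the divergence, from mean-zero $L^2$ to $H^1_0$.
* For $u\in H^1_0$, one has $\|u\|_{H^2}+\|\nabla\tilde p\|\lesssim\|\mu\Delta u-\nabla\tilde p\|+\|\operatorname{div}u\|_{H^1}$ whenever the right side is finite.

Note also that $[\varphi]\lesssim\|\nabla\varphi\|$ on $H_0^1$, and that $|W(\xi,\varphi)|\le[\xi][\varphi]$.

### 2.3 Local theory

Write (1.2) as
$$\rho u_t-\mu\Delta u+\nabla\tilde p=f_0,\qquad\operatorname{div}u=\operatorname{div}R,\qquad u|_{\partial\Omega}=0,\tag{2.6}$$
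where
$$f_0=\partial_B^2\eta-(\nabla_h\Gamma,0)+\mu\operatorname{div}((G-I)\nabla u)-(A-I)\pi,\qquad R=(I-A^T)u .$$

First regard $f_0$ and $R$ as given, with $R_3=0$ on the walls and $u^0-R(0)$ orthogonal to gradients. Testing with $u_t-R_t$ removes the pressure. The term $\int\Delta u\cdot R_t$ is absorbed using the stationary estimate, and we get
$$\frac d{dt}\|\nabla u\|^2+c\|(u_t,\nabla^2u,\nabla\tilde p)\|^2\lesssim\|(f_0,R_t)\|^2+\|\operatorname{div}R\|_{H^1}^2.\tag{2.7}$$

This linear problem is solvable whenever the right side of (2.7) is integrable. To see this, subtract the Dirichlet heat flow of $u^0$ from $u$ and $R$, and then subtract from $R$ its initial value. Mollify $R$ one-sidedly in time and remove its divergence with the stationary problem. Solve the remaining divergence-free problem by Galerkin's method, and pass to the limit using (2.7).

**Lemma 5.** *If the data are admissible and $\|\nabla\eta^0\|_{2,\infty}$ is small, then (1.2) has a unique local solution in the class of Theorem 1. Its existence time depends only on an upper bound for $\|\nabla^2\eta^0\|_{M-1}+\|\nabla u^0\|_{M-1}$.*

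*Proof.* We use the Lagrangian contraction argument, as in [5]. The norms $\|\cdot\|_{H^2(\mathbb T)}+\lambda\|\cdot\|_{H^{M-1}(\mathbb T)}$ are algebra norms, uniformly in $\lambda\in(0,1]$. Choose $\lambda$ so that $\nabla\eta^0$ is small in $L^\infty_z$ with values in this algebra, and use this horizontal norm below.

Measure a pair $(u,\pi)$ with $u(0)=u^0$ by the $L^\infty_tL^2_z$ norm of $\nabla u$ plus the $L^2_tL^2_z$ norm of $(u_t,\nabla^2u,\pi)$. Given such a pair, form $\eta=\eta^0+\int_0^tu$, $\Gamma$, $f_0$ and $R$. Solve (2.6), and take $\nabla\tilde p+(\nabla_h\Gamma,0)$ as the new $\pi$.

In $f_0$, $R_t$ and $\nabla\operatorname{div}R$, the quantities $u_t,\nabla^2u,\pi$ have small coefficients. The other terms are linear in $\eta$, or are polynomials in $\nabla\eta$ times $\nabla^2\eta\,\nabla u$ or $u\,\nabla u$. Agmon's inequality gains a factor $T^{1/4}$ in the $L^2_tL^\infty_z$ norm of $\nabla u$. Time integration gains $T^{1/2}$ in the $L^\infty_tL^2_z$ norm of $\nabla^2(\eta-\eta^0)$. The same gains hold for differences. By (2.7), the map is a contraction on a large ball when $T$ is small.

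At the fixed point, $\partial_t\det\nabla X=A:\nabla u=0$. The difference estimate also gives uniqueness. ∎

## 3. Time weights

Fix a solution on $[0,T]$. All constants below are independent of $T$. For a function $F(t)\ge0$, set
$$|F|_{r,w}=\sup_{i\ge0}\|\tau^wF\|_{L^r(I_i,\,dt/\tau)},\qquad I_i=\{t\in[0,T]:2^i\le\tau\le2^{i+1}\}.$$
We write $F=O_r(K\tau^{-w})$ if $|F|_{r,w}\lesssim K$. Such bounds multiply by Hölder's inequality, and they become weaker as $r$ decreases. If $F=O_1(\tau^{-w})$, then $\int_0^tF\lesssim\tau^{1-w}$ for $w<1$, and $\int_t^TF\lesssim\tau^{1-w}$ for $w>1$.

For $5\le m\le M$ and $|s|\le\frac12$, define

$$
\begin{aligned}
\mathcal N_{m,s}=\varepsilon&+\big|\|\nabla_h\nabla\eta\|_{m-1}\big|_{\infty,s}+\big|[\eta]_{m-1}+\|u\|_{m-1}\big|_{\infty,s+1/2}\\
&+\big|[\eta]_m+\|(u_t,\nabla^2u,\pi)\|_{m-1}\big|_{2,s+1/2}+\big|\|\nabla u\|_{m-1}\big|_{2,s+1}.
\end{aligned}
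$$

Put $\delta=\mathcal N_{5,\sigma}+\mathcal N_{M,-1/2}$. **In Sections 3–5 we assume that $\delta$ is small.** Our goal is to prove $\delta\lesssim\varepsilon$.

Say that a field $F$ has *type* $(j,p,r;w)$ if, for all such $m$ and $s$,
$$\|F\|_{m-j,p}=O_r(\mathcal N_{m,s}\,\tau^{-s-w}).$$
A horizontal derivative raises $j$ by one. With $w_0=\frac12-\sigma$, we have the following types.

| Field | Types |
|---|---|
| $\nabla_h\nabla\eta$ | $(1,2,\infty;0)$ and $(2,\infty,\infty;-\frac5{16})$ |
| $\nabla^2\eta$ | $(1,2,\infty;-\frac58)$ |
| $\nabla_h\eta$ | $(1,\infty,2;w_0)$ and $(2,\infty,\infty;w_0)$ |
| $\eta_3$ | $(1,\nu,\infty;\frac12)$ |
| $u$ | $(1,2,\infty;\frac12)$ and $(1,\infty,2;1)$ |
| $\nabla u$ | $(1,2,2;1)$ and $(1,\infty,2;\frac34)$ |
| $u_t,\ \nabla^2u,\ \pi$ | $(1,2,2;\frac12)$ |

The row for $\nabla_h\eta$ is Lemma 4(a). The row for $\nabla^2\eta$ follows by integrating $\|\nabla^2u\|_{m-1}=O_1(\mathcal N_{m,s}\tau^{-s-3/8})$. The other entries follow from the definition and Agmon's inequality in $z$. Integrating $\nabla u$ in time also gives
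$$\|\nabla\eta\|_{m-1,\infty}\lesssim\mathcal N_{m,s}\qquad\text{if }s>\tfrac14.\tag{3.1}$$
In particular, $\|\nabla\eta\|_{L^\infty}\lesssim\delta$.

We use two rules, in which $\mathcal N=\mathcal N_{m,s}$ and $1\le j\le3$.

**Product rule.** Suppose that $F,F'$ have types $(j,p,r;w)$ and $(j,p',r';w')$, and that $|\gamma|+|\gamma'|\le m-j$. Then
$$\|\partial^\gamma F\,\partial^{\gamma'}F'\|_{0,p''}=O_{r''}(\delta\mathcal N\tau^{-s-\sigma-w-w'}),$$
where $p'',r''$ are given by Hölder's inequality.

Indeed, for fixed $z$ the tame estimate bounds the $L^2(\mathbb T)$ norm by $\|F\|_{H^{m-j}}\|F'\|_{H^2}+\|F\|_{H^2}\|F'\|_{H^{m-j}}$. The $H^2$ factors are controlled by $\mathcal N_{5,\sigma}$, because $5-j\ge2$.

**Multiplier rule.** Multiplication by a polynomial $Q$ in $\nabla\eta$ preserves types. It gains a factor $\delta$ if $Q(0)=0$.

This follows from $\sigma>\frac5{16}$ and Moser's estimate
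$$\|QF\|_{H^n}\lesssim\|Q\|_{L^\infty}\|F\|_{H^n}+\|\nabla_h\nabla\eta\|_{H^{n-1}}\|F\|_{H^2}.$$

In particular, $\nabla_hA$ and $\nabla_hG$ have the types of $\nabla_h\nabla\eta$, while $N-e_3$ has the types of $\nabla_h\eta$.

## 4. Energy estimates

**Proposition 6.** *Let $\mathcal Y=\big|\|\nabla_h\nabla\eta\|_4\big|_{2,\sigma}$. Then*
$$\mathcal N_{M,-1/2}\lesssim\varepsilon,\qquad\mathcal N_{5,\sigma}\lesssim\varepsilon+\mathcal Y.$$

*Proof.* Let $(m,s)$ be $(M,-\frac12)$ or $(5,\sigma)$. The integrations by parts below are justified by horizontal mollification. At order $M$, the equation is paired with $H_0^1$ by duality.

For $|\alpha|\le m$, the product rule gives
$$\|[\partial^\alpha,G]\nabla u\|=O_2(\delta\mathcal N\tau^{-s-1}),\qquad\|[\partial^\alpha,A]\pi\|_{0,1}=O_2(\delta\mathcal N\tau^{-s-\sigma-1/2}).\tag{4.1}$$

**Step 1: coercivity.** Let $1\le|\alpha|\le m$. Set $\varphi=\partial^\alpha\eta$, $\xi=A^T\varphi\in H^1_0$, and
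$$\mathfrak e_\alpha=\|\operatorname{div}\xi\|+[\xi-\varphi].$$
We claim that
$$\mathfrak e_\alpha=O_2(\delta\mathcal N\tau^{-s-1/2}),\quad\text{with }O_\infty\text{ in place of }O_2\text{ if }|\alpha|\le m-1.\tag{4.2}$$

Write $\partial^\alpha=\partial^{\alpha'}\partial_a$. Since $A:\nabla\partial_a\eta=0$,
$$\operatorname{div}\xi=-[\partial^{\alpha'},N]\cdot\partial_z\partial_a\eta-[\partial^{\alpha'},Ae_b]\cdot\partial_b\partial_a\eta .$$
In each term, $|\alpha|-2$ derivatives fall on two factors. One factor has type $(1,2,\infty;0)$. The other has the types of $\nabla_h^2\eta$, namely $(2,\infty,2;w_0)$ and $(3,\infty,\infty;w_0)$. Since $\sigma+w_0=\frac12$, the product rule bounds $\operatorname{div}\xi$ as claimed.

Next, $\xi_3=N\cdot\varphi$, so
$$[\xi-\varphi]\lesssim\delta\|\partial_B\varphi\|+\big(\|\nabla_hA\|_2+\|N-e_3\|_{2,\infty}\big)\|\varphi\|_{0,\infty}\lesssim\delta[\varphi]+\delta\tau^{-\sigma}\|\varphi\|_{0,\infty}.$$
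This proves (4.2). Applying (E) to $\xi-\mathcal B\operatorname{div}\xi$ gives
$$W(\partial^\alpha\eta)\ge c[\partial^\alpha\eta]^2-C\mathfrak e_\alpha^2.\tag{4.3}$$

**Step 2: testing with the displacement.** Put $K_\alpha=\int\rho\,\partial^\alpha u\cdot\varphi+\frac\mu2\int G\nabla\varphi:\nabla\varphi$. Apply $\partial^\alpha$ to (1.2), test with $\varphi$, and use (2.4). This gives

$$
\begin{aligned}
K_\alpha'+W(\varphi)={}&\int\rho|\partial^\alpha u|^2+\frac\mu2\int G_t\nabla\varphi:\nabla\varphi-\mu\int[\partial^\alpha,G]\nabla u:\nabla\varphi\\
&-\int[\partial^\alpha,A]\pi\cdot\varphi+\int\partial^\alpha p\operatorname{div}\xi+\int\varphi_3(\xi_3-\varphi_3)\,d\omega .
\end{aligned}
$$

We have $\|G_t\|_{L^\infty}=O_2(\delta\tau^{-1})$, $\|\partial^\alpha p\|\lesssim\|\pi\|_{m-1}$, and $\|\varphi\|_{0,\infty}=O_2(\mathcal N\tau^{-s-w_0})$. By (4.1) and (4.2), the last five integrals are therefore $O_1(\delta\mathcal N^2\tau^{-2s-1})$.

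Let $K=\sum_{1\le|\alpha|\le m}K_\alpha$. Using (4.3) and (2.3), we obtain
$$K'+c[\eta]_m^2\le C\|\nabla u\|_{m-1}^2+O_1(\delta\mathcal N^2\tau^{-2s-1}).\tag{4.4}$$

**Step 3: testing with the velocity, at one order lower.** For $0\le|\alpha|\le m-1$, put $E_\alpha=\int\rho|\partial^\alpha u|^2+W(\partial^\alpha\eta)$. By (2.4),

$$
\begin{aligned}
\tfrac12E_\alpha'+\mu\int G\nabla\partial^\alpha u:\nabla\partial^\alpha u={}&-\mu\int[\partial^\alpha,G]\nabla u:\nabla\partial^\alpha u\\
&+\int\partial^\alpha\big(\eta_3(N-e_3)\big)\cdot\partial^\alpha u\,d\omega+\int\partial^\alpha(pA):\nabla\partial^\alpha u .
\end{aligned}
$$

We claim that the right side is $O_1(\delta\mathcal N^2\tau^{-2s-2})$. For the first integral, use (4.1). For the second, multiply the types $(1,\nu,\infty;\frac12)$ and $(1,\infty,2;w_0)$, and use the type $(1,\infty,2;1)$ of $u$.

For the third integral, use $\partial^\alpha(A:\nabla u)=0$. It becomes a linear combination of the terms
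$$J=\int\partial^{\alpha'}p\;\partial^\gamma A:\nabla\partial^{\alpha''}u,\qquad0<\gamma\le\alpha,\quad\{\alpha',\alpha''\}=\{\alpha,\alpha-\gamma\}.$$
Now $\partial_aA_{ij}=\partial_lV^a_{ijl}$, where
$$V^a_{ijl}=\epsilon_{ikn}\epsilon_{jlr}\,\partial_a\eta_k\,\partial_rX_n .$$
The tensor $V^a$ is antisymmetric in $j,l$, vanishes on the walls, and has the types of $\nabla_h\eta$. Write $\partial^\gamma=\partial^{\gamma'}\partial_a$ and $V=\partial^{\gamma'}V^a$. Then (2.4) gives
$$J=-\int\partial^{\alpha'}\pi_l\,V_{ijl}\,\partial_j\partial^{\alpha''}u_i-\int\partial^{\alpha'}\eta_3\,V_{ib3}\,\partial_b\partial^{\alpha''}u_i\,d\omega .$$

In the first integral, group $V$ with the factor carrying $\partial^{\alpha-\gamma}$. This pair carries at most $m-2$ derivatives, so we may use the type $(2,\infty,\infty;w_0)$ of $V^a$. The total decay exponent is $2s+\sigma+w_0+\frac12+1=2s+2$.

If $\alpha'=\alpha$, treat the second integral in the same way, using the type $(2,\infty,2;1)$ of $\nabla_hu$. If $\alpha''=\alpha$, integrate $\partial_b$ by parts. Then at most $m-1$ derivatives fall on $\eta_3$ and $V^a$, and the estimate is the one used for $\eta_3(N-e_3)$. This proves the claim.

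Let $E=\vartheta_0E_0+\sum_{1\le|\alpha|\le m-1}E_\alpha$, with $\vartheta_0>0$ small. Then
$$E'+c\|\nabla u\|_{m-1}^2\le O_1(\delta\mathcal N^2\tau^{-2s-2}).\tag{4.5}$$
By (2.3), (4.2) and (4.3), $E$ is comparable to $\|u\|_{m-1}^2+[\eta]_{m-1}^2$, up to an error $O_\infty(\delta^2\mathcal N^2\tau^{-2s-1})$.

**Step 4: time weights.** Let $\lambda=\lambda_0+\vartheta t$, with $\lambda_0$ large and $\vartheta>0$ small. Put
$$\Phi=K+\lambda E,\qquad\Psi=[\eta]_m^2+\lambda\|\nabla u\|_{m-1}^2 .$$
By (4.4) and (4.5),
$$\Phi'+c\Psi\le O_1(\delta\mathcal N^2\tau^{-2s-1}).\tag{4.6}$$
The cross terms in $K$ are bounded by $C\|u\|_{m-1}\|\nabla_h\nabla\eta\|_{m-1}$. Hence
$$\|\nabla_h\nabla\eta\|_{m-1}^2+\tau\big(\|u\|_{m-1}^2+[\eta]_{m-1}^2\big)\lesssim\Phi+C\delta^2\mathcal N^2\tau^{-2s}.$$
Also $\Phi\le C(\|\nabla_h\nabla\eta\|_{m-1}^2+\lambda\Psi)$, with $C$ independent of $\vartheta$.

For $s=-\frac12$, integrating (4.6) gives $\Phi+c\int_0^t\Psi\lesssim(\varepsilon^2+\delta\mathcal N^2)\tau$.

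For $s=\sigma$, multiply (4.6) by $\lambda^2$. Since $\vartheta$ is small,
$$(\lambda^2\Phi)'+c\lambda^2\Psi\le C\lambda\|\nabla_h\nabla\eta\|_4^2+O_1(\delta\mathcal N^2\tau^{1-2\sigma}).$$
Therefore $\lambda^2\Phi+c\int_0^t\lambda^2\Psi\lesssim(\varepsilon^2+\mathcal Y^2+\delta\mathcal N^2)\tau^{2-2\sigma}$.

We have now bounded every part of $\mathcal N$, except the norm of $(u_t,\nabla^2u,\pi)$, by a constant times $\varepsilon+\delta^{1/2}\mathcal N$, with $\mathcal Y$ added when $s=\sigma$.

**Step 5: the remaining part.** Apply (2.7) with $m-1$ horizontal derivatives. Terms with a coefficient $A-I$ or $G-I$ are handled by the multiplier rule. The terms $Q\nabla^2\eta\,\nabla u$ and $Qu\,\nabla u$ are handled by the product rule; for the former, note that $\sigma-\frac58+\frac34\ge\frac12$. Together with (2.5), this gives
$$\frac d{dt}\|\nabla u\|_{m-1}^2+c\|(u_t,\nabla^2u,\pi)\|_{m-1}^2\le C[\eta]_m^2+O_1(\delta^2\mathcal N^2\tau^{-2s-1}).$$
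Multiply by $\tau^2$ and integrate. By Step 4, the remaining part of $\mathcal N$ obeys the same bound as the others. Absorbing $\delta^{1/2}\mathcal N$ finishes the proof. ∎

## 5. Decay

**Proposition 7.** *With $\varepsilon_1=\varepsilon+\delta^2$, we have $\mathcal Y^2\lesssim\varepsilon_1(\varepsilon_1+\mathcal N_{5,\sigma})$.*

*Proof.* In this proof we can afford to lose horizontal derivatives. Let $\kappa=\frac1{40}$ and $n=\ell+7$. Since $n+2=5(1-\kappa)+\kappa M$, interpolation gives
$$\mathcal N_{n+2,\,\sigma-\kappa}\lesssim\delta .$$
We use the table of types with this pair $(m,s)$. By (3.1), $\nabla\eta$ is small in the algebra $L^\infty_zH^{n+1}$.

**Step 1: removing the mean displacement.** The horizontal mean of $\eta_h$ need not decay. Let $\psi(z)$ be its value at time $T$, and put
$$X_*=(y_h+\psi(z),z),\qquad A_*=\operatorname{Cof}\nabla X_*=I-e_3\otimes(\psi',0),\qquad G_*=A_*^TA_* .$$
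Set $\tilde\eta=\eta-(\psi,0)$, $\tilde A=A-A_*$ and $\tilde G=G-G_*$. Then
$$\|(\nabla\tilde\eta,\tilde A,\tilde G)\|_{n+1}\lesssim\delta\tau^{-\sigma+\kappa},\qquad\|(\nabla\tilde\eta,\tilde A,\tilde G)\|_{n+1,\infty}\lesssim\delta\tau^{5/16-\sigma+\kappa}.\tag{5.1}$$
Indeed, the nonzero modes of $\nabla\tilde\eta$ are controlled by $\nabla_h\nabla\eta$. The mean of $\partial_z\tilde\eta_h$ is the mean of $-\int_t^T\partial_zu_h$. Finally, $\partial_z\eta_3$ is controlled by (2.2).

By (2.2), the function $D=A_*:\nabla\eta$ satisfies
$$D=\nabla_h\eta_3\cdot\partial_z\tilde\eta_h-\partial_z\eta_3\operatorname{div}_h\eta_h-(\partial_1\eta\times\partial_2\eta)\cdot\partial_zX .$$
We have $\|\nabla_h\eta_3\|_{5,\infty}\lesssim\|\partial_z\eta_3\|_6\lesssim\|\nabla_h\eta\|_6$ and $\|\nabla_h\eta\|_{5,\infty}\lesssim\|\nabla\tilde\eta\|_6$. Lemma 4(b) therefore gives
$$\|D\|_5\lesssim\|\nabla_h\eta\|_6\|\nabla\tilde\eta\|_6\lesssim\delta^2\tau^{1/2-4\sigma+2\kappa}\le\delta^2\tau^{-\sigma-9/16}.\tag{5.2}$$
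In particular, $\int_0^t\|D\|_5\lesssim\delta^2\tau^{1/2-\sigma}$.

**Step 2: second normal derivatives.** Call a field *regular* if its $\|\cdot\|_{n,\infty}$ norm is $O_1(\delta\tau^{-\sigma-1/4+\kappa})$. Call it *negligible* if this norm is $O_1(\delta^2\tau^{-17/16})$.

The fields $\nabla u$, $\nabla_h\nabla u$, $\pi_h$ and $\partial_B^2\eta$ are regular, by the table, (2.5) and Lemma 4(e). The product $u\,\nabla_hu$ is negligible. Since $\|\nabla_h\eta\|_{n,\infty}\lesssim\delta\tau^{-1/2+\kappa}$, the product of $\nabla_h\eta$ with a regular field is negligible.

Let $Z=(\partial_z^2u,\pi_3)$ and $\zeta=\partial_z^2\eta$. The momentum equation and the identity $\partial_z(A:\nabla u)=0$ read
$$-\mu|N|^2\partial_z^2u+\pi_3N=-\rho u_t+r_1,\qquad N\cdot\partial_z^2u=r_2 .$$
The coefficients $N$ and $G_{33}=|N|^2$ depend only on $\nabla_h\eta$. Hence $r_1,r_2$ are sums of regular fields and terms $Q\,\zeta\,\nabla_hu$.

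Since $N$ is close to $e_3$, we can solve this system for $Z$ in the algebra $L^\infty_zH^n$. The result is
$$Z=\partial_t(\rho\mathcal Mu)+\text{regular}+O(\zeta\,\nabla_hu),$$
where $\mathcal M$ is a matrix depending analytically on $\nabla_h\eta$. The last term is bilinear, with coefficients bounded in that algebra.

Let $\mathcal M'$ consist of the first three rows of $\mathcal M$, and put $\hat\zeta=\zeta-\rho\mathcal M'u$. Then $\hat\zeta_t=\text{regular}+O(\hat\zeta\,\nabla_hu)$, and $\|\hat\zeta(0)\|_{n,\infty}\lesssim\varepsilon$. The norm $\|\nabla_hu\|_{n,\infty}=O_2(\delta\tau^{-1-\sigma+\kappa})$ is integrable in time. Gronwall's inequality in $H^n(\mathbb T)$, for almost every fixed $z$, gives
$$\|\hat\zeta\|_{n,\infty}\lesssim\delta\tau^{3/4-\sigma+\kappa}.$$
Thus $\zeta\,\nabla_hu$ is regular. Consequently, for every polynomial $S$ in $\nabla_h\eta$ with $S(0)=0$,
$$SZ=\partial_t(\rho S\mathcal Mu)+\text{negligible}.\tag{5.3}$$

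**Step 3: the integrated equation.** Integrating (1.2) in time gives
$$-\mu\operatorname{div}(G_*\nabla\eta)+A_*\int_0^t\pi-\partial_B^2\int_0^t\eta=H,\tag{5.4}$$
where
$$H=\rho(u^0-u)-\mu\operatorname{div}(G_*\nabla\eta^0)+\int_0^t\big(\mu\operatorname{div}(\tilde G\nabla u)-\tilde A\pi\big).$$
We claim that $H=H_1+H_2e_3+H_3$, with
$$\|H_1\|_{n,\infty}+\|H_2\|_n\lesssim\varepsilon_1,\qquad\sum_{|\alpha|\le5}\|\partial^\alpha H_3\|_{H^{-1}}=O_2(\varepsilon_1\tau^{-\sigma}).\tag{5.5}$$

*The pressure term.* By (2.2), the entries $\tilde A_{ab}$ have the form $Q\nabla_h\eta$. Hence
$$\tilde A\pi=(N-e_3)\pi_3+(\tilde A_{3a}\pi_a)e_3+\text{negligible}.$$
The first term is covered by (5.3). By (5.1) and (2.5), $\|\tilde A_{3a}\pi_a\|_n=O_2(\delta^2\tau^{-2\sigma-1/2+2\kappa})$. This is integrable in time, and the second term gives $H_2$.

*The viscous term.* Since $(G_*)_{33}=1$,

$$
\begin{aligned}
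\operatorname{div}(\tilde G\nabla u)={}&(|N|^2-1)\partial_z^2u+\partial_t(\partial_z\tilde G_{3a}\,\partial_a\eta)-(\partial_z\partial_tG_{3a})\,\partial_a\eta\\
&+\big\{\partial_z|N|^2\,\partial_zu+\tilde G_{3a}\partial_z\partial_au+\partial_a(\tilde G_{aj}\partial_ju)\big\}.
\end{aligned}
$$

The expression in braces is $O_2(\delta^2\tau^{-7/16-2\sigma+2\kappa})$ in $\|\cdot\|_{n,\infty}$, so it is negligible. The first term is covered by (5.3).

For the third term, note that $G_{3a}=N\cdot Ae_a=S_a\cdot\partial_zX$, with $S_a$ a polynomial in $\nabla_h\eta$. By Step 2, $\partial_z\partial_tG_{3a}=S_a\cdot\partial_z^2u+\text{regular}$. So the third term is also covered by (5.3), up to a negligible field.

*Collecting terms.* Put the time integrals of negligible fields, and all contributions from $t=0$, into $H_1$. The only contributions from $t=0$ that involve $\psi''$ combine as
$$\operatorname{div}(G_*\nabla\eta^0)+\partial_z\tilde G_{3a}(0)\,\partial_a\eta^0=(G_*)_{jk}\partial_j\partial_k\eta^0+\partial_zG_{3a}(0)\,\partial_a\eta^0 .$$
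Thus $\psi''$ cancels, and $\|H_1\|_{n,\infty}\lesssim\varepsilon_1$.

What remains is $H_3=-\rho u+\rho S\mathcal Mu+\mu\,\partial_z\tilde G_{3a}\,\partial_a\eta$, for some $S$ as in (5.3). Integrating by parts in $z$,
$$\sum_{|\alpha|\le5}\|\partial^\alpha H_3\|_{H^{-1}}\lesssim\|u\|_5+\|\tilde G\|_{5,\infty}\|\nabla_h\nabla\eta\|_5 .$$
The bound $\mathcal N_{M,-1/2}\lesssim\varepsilon$ gives $\|u\|_5\lesssim\|\nabla u\|_5=O_2(\varepsilon\tau^{-1/2})$. The other term is at most $C\delta^2\tau^{5/16-2\sigma+2\kappa}\le C\delta^2\tau^{-\sigma}$. This proves (5.5).

**Step 4: a first-order problem.** Let
$$V_*=\{\varphi\in H_0^1:A_*:\nabla\varphi=0\},\qquad\mathfrak a(\xi,\varphi)=\mu\int G_*\nabla\xi:\nabla\varphi,\qquad|\!|\!|\varphi|\!|\!|=\|\nabla\varphi\|+\tau^{1/2}[\varphi].$$
Composition with $X_*^{-1}$ multiplies each Fourier coefficient by $e^{-ik\cdot\psi(z)}$. It maps $V_*$ onto the divergence-free fields, preserves $W$ and $[\cdot]$, and changes $H^1$ norms by bounded factors. Thus (E) and Lemma 4(d) transfer to $V_*$. Conjugating $\mathcal B$ in the same way gives a bounded right inverse $\mathcal B_*$ of $A_*:\nabla$.

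Fix $1\le|\alpha|\le5$, and set
$$\Theta=\int_0^t(\partial^\alpha\eta-\mathcal B_*\partial^\alpha D)\in V_* .$$
Apply $\partial^\alpha$ to (5.4) and test with $\varphi\in V_*$. The field $A_*^T\varphi$ is divergence-free and has third component $\varphi_3$. So (2.4) gives
$$\mathfrak a(\Theta_t,\varphi)+W(\Theta,\varphi)=\langle\partial^\alpha H,\varphi\rangle-\mathfrak a(\mathcal B_*\partial^\alpha D,\varphi)-W\Big(\mathcal B_*\!\int_0^t\partial^\alpha D,\varphi\Big).$$

Estimate the contribution of $H_1$ by Lemma 4(c), and that of $H_2$ by Lemma 4(d). The sums over $k$ converge because $n=\ell+7$. By (5.2) and (5.5), the right side is bounded by
$$\chi(t)\,|\!|\!|\varphi|\!|\!|,\qquad\chi=O_2(\varepsilon_1\tau^{-\sigma}).$$

Take $\varphi=\Theta$. Using (E) and $\Theta(0)=0$, we get
$$\|\nabla\Theta\|^2+\int_0^t[\Theta]^2\lesssim\Big(\int_0^t\chi\Big)^2+\int_0^t\tau\chi^2\lesssim\varepsilon_1^2\tau^{2-2\sigma}.$$

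Next take $\varphi=\tau\Theta_t$. We have $W(\Theta)\ge0$, and $|\!|\!|\Theta_t|\!|\!|=O_2((\mathcal N_{5,\sigma}+\delta^2)\tau^{-\sigma})$ by (5.2). Therefore
$$\int_0^t\tau\|\nabla\Theta_t\|^2\lesssim\int_0^t[\Theta]^2+\int_0^t\tau\chi\,|\!|\!|\Theta_t|\!|\!|\lesssim\varepsilon_1(\varepsilon_1+\mathcal N_{5,\sigma})\tau^{2-2\sigma}.$$
Since $\partial^\alpha\eta=\Theta_t+\mathcal B_*\partial^\alpha D$, summing over $\alpha$ proves the proposition. ∎

## 6. Proof of Theorem 1

Propositions 6 and 7, with Young's inequality, give $\delta\lesssim\varepsilon+\delta^2$. Hence $\delta\lesssim\varepsilon$ as long as $\delta$ is small. The quantity $\delta$ is continuous in $T$, and it is $O(\varepsilon)$ as $T\to0$. For small $\varepsilon$, the bound $\delta\lesssim\varepsilon$ therefore holds throughout the interval of existence.

This bound keeps $\|\nabla\eta\|_{2,\infty}$ small, by (3.1). It also keeps $\|\nabla^2\eta\|_{M-1}+\|\nabla u\|_{M-1}$ bounded on bounded time intervals. By Lemma 5, the solution is global.

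The stated rates follow from $\mathcal N_{5,\sigma}\lesssim\varepsilon$, the table of types and (2.2). Finally, $\eta$ has a small Lipschitz constant and vanishes on the walls. So $X(t)$ is a bi-Lipschitz map of $\Omega$ onto itself, and we obtain a solution of (1.1). ∎

## 7. Sharpness and the thresholds

**Proof of Proposition 2.** We may assume that $\xi$ has only the frequencies $\pm k$. By density, we may also assume that it is smooth and compactly supported.

For the growing mode we use the variational device of Guo and Tice [6]. For $\lambda>0$, let $e(\lambda)$ be the minimum of $\lambda\mu\|\nabla\varphi\|^2+W(\varphi)$ over divergence-free $\varphi\in H_0^1$ with these frequencies and $\int\rho|\varphi|^2=1$. On such fields $W$ is continuous in $L^2$, so the minimum is attained.

The function $e$ is concave, hence continuous. It is bounded below and has a negative limit at $0$. Thus $\lambda^2+e(\lambda)=0$ for some $\lambda>0$. If $\varphi$ is the corresponding minimizer, then $e^{\lambda t}\varphi$ solves the linearized problem.

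For the nonlinear statement, test (1.2) with $u$. This shows that
$$\mathcal E=\int\tfrac12\rho|u|^2+\tfrac12|\partial_B\eta|^2+g\rho\eta_3$$
is nonincreasing. Take $u^0=0$, and let $X^0$ be the flow of $\xi$ at a small time $s$. Then $\eta^0=s\xi+\frac12s^2\xi\cdot\nabla\xi+O(s^3)$, and so
$$\mathcal E(0)=\tfrac12s^2W(\xi)+O(s^3)<0.$$
Hence $\int g\rho\eta_3\le\mathcal E(0)<0$ for as long as the solution exists. ∎

**Proof of Corollary 3.** Consider a divergence-free mode with frequency $k$ and vertical component $w(z)$. Its magnetic energy, per unit horizontal area, is at least
$$\int_0^1(k\cdot B)^2\big(|w|^2+|k|^{-2}|w'|^2\big)\,dz.\tag{7.1}$$
Equality holds when the horizontal component is parallel to $k$. The profiles $w$ that occur are dense in $H_0^1(0,1)$. In particular, slip and no-slip walls give the same critical number.

(i) Put $f=k\cdot B_0/|k|$. By compactness, $f^2+f'^2\ge c>0$ uniformly in $k$. So $[0,1]$ splits into boundedly many intervals, on each of which $|f|$ or $|f'|$ is bounded below. This gives (S).

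Integration by parts gives
$$\int f'^2|w|^2=-\int ff''|w|^2-2\operatorname{Re}\int ff'w\bar w' .$$
It follows that $\|w\|_{L^2}\lesssim\|fw\|_{L^2}+\|fw'\|_{L^2}$. By (7.1), $\|\xi_3\|\lesssim\|\partial_{B_0}\xi\|$ for divergence-free $\xi$. Hence $\beta_c<\infty$.

For $\beta>\beta_c$, we get $W(\xi)\ge(1-\beta_c^2/\beta^2)\|\partial_B\xi\|^2\gtrsim[\xi]^2$, which is (E). For $\beta<\beta_c$, the form $W$ takes a negative value, by the definition of $\beta_c$.

(ii) Here $f'^2=\theta^2(1-f^2)$ and $f''=-\theta^2f$. Therefore
$$0\le\int\big|fw'+\tfrac12f'w\big|^2=\int f^2\big(|w'|^2+\tfrac34\theta^2|w|^2\big)-\tfrac14\theta^2\int|w|^2 .$$
By (7.1), $\|\partial_{B_0}\xi\|^2\ge\frac14\theta^2\|\xi_3\|^2$. This gives the upper bound for $\beta_c$.

For the lower bound, recall that lattice directions are dense. We can therefore choose $k$ so that $f$ has an interior zero $z_0$ arbitrarily near a maximum point of $\rho'$. At this zero, $|f'(z_0)|=|\theta|$. The constant in Hardy's inequality
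$$\int(z-z_0)^2|w'|^2\ge\tfrac14\int|w|^2$$
is optimal, and the inequality is invariant under dilations about $z_0$. Concentrating almost optimal profiles at $z_0$ in (7.1) gives the lower bound.

(iii) Minimize (7.1) over profiles with $w=1$ at the interface. The minimizer is a hyperbolic sine in each layer, and the minimum is
$$\sum_\pm\frac{(k\cdot B_\pm)^2}{|k|}\coth(|k|L_\pm).$$
The gravitational term for such a profile equals $g(\rho_+-\rho_-)$. The stated inequality therefore gives (E), and the opposite strict inequality gives a negative value of $W$. ∎
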